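\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Smoothability of 4--manifolds and the word problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove that no algorithm can decide whether a closed topological 4--manifold admits a smooth structure or, equivalently, a triangulation. The main tool is a version of Furuta's $10/8$ inequality for the $L^2$--Betti numbers of coverings with sofic deck group. We also obtain closed spin 4--manifolds with vanishing Kirby--Siebenmann invariant which are not smoothable although all their finite coverings satisfy the $11/8$ inequality.
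\end{abstract}

\maketitle

\section{Introduction}

Since the work of M. Freedman~\cite{F} and S. Donaldson~\cite{D}, it has been known that a closed topological 4--manifold can fail to be smoothable even if its Kirby--Siebenmann invariant vanishes, something which does not happen in dimensions five, six and seven. For simply connected manifolds the additional obstructions are largely understood. What remains is the gap between M. Furuta's $10/8$ inequality~\cite{Fu} and the $11/8$ conjecture, and if the conjecture holds, smoothability can be read off from the intersection form and the Kirby--Siebenmann invariant. For other fundamental groups, further obstructions have been found by applying gauge theory to finite coverings, see~\cite{Bo}, \cite{LL} and~\cite{FHMT}.

This raises the question whether there is a complete criterion for smoothability which can be checked on a finite description of the manifold. A. Markov's theorem on the homeomorphism problem~\cite{Ma} does not address this, as all his manifolds are smooth, and to our knowledge the question has remained open. We show that there is no such criterion. To every word $w$ in the generators of a finitely presented sofic group we associate a closed 4--manifold which is smoothable if and only if $w$ represents the identity (see Theorem~\ref{criterion}). It follows that smoothability is undecidable, even among spin manifolds with vanishing Kirby--Siebenmann invariant, fixed homology and fixed intersection form (see Theorem~\ref{undecidable}).

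Our starting point is the idea behind the homology cobordism invariants of C. Bohr and R. Lee~\cite{BL}. After closing up a spin 4--manifold with a spin cap, Furuta's inequality applies to it, with an error bounded by the size of the cap. We use this for larger and larger finite models of an infinite covering. The boundary now varies, and the main task is to find caps whose size is negligible in the limit. The outcome is a $10/8$ inequality for $L^2$--Betti numbers (see Theorem~\ref{inequality}). Such an inequality was proposed by T. Kato~\cite{Ka}, and for residually finite groups it follows from W. L\"uck's approximation theorem. We prove it for all sofic groups. This class, unlike the residually finite one, contains finitely presented groups with unsolvable word problem.

\section{A signature inequality for infinite coverings}

Recall that, by the theorems of Furuta~\cite{Fu} and, in the definite case, Donaldson~\cite{D}, every closed smooth spin 4--manifold $Z$ satisfies
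\begin{equation}\label{furuta}
b_2(Z) \geq \frac{5}{4} |\sigma(Z)|.
\end{equation}
There is no condition on the fundamental group, and $Z$ need not be connected. As PL manifolds of dimension at most five have essentially unique smoothings, we pass freely between the smooth and the PL category.

\begin{defn}
Let $G$ be a discrete group. A complex over $G$ is a finite CW complex $X$ together with a principal $G$--bundle $\widetilde X \rightarrow X$. Let $P$ be the orthogonal projection from the square summable $i$--chains of $\widetilde X$ to the kernel of the combinatorial Laplacian. We put
\[
b_i^G(X) = \sum_{\tau} \langle P \tilde\tau, \tilde\tau \rangle,
\]
where $\tau$ runs over the $i$--cells of $X$ and $\tilde\tau$ is any lift of $\tau$.
\end{defn}

These are the usual $L^2$--Betti numbers, and we refer to~\cite[Chapter 1]{L} for the following facts. They are invariant under homotopy equivalences over $G$, so they are also defined for compact topological manifolds. They are defined for pairs, satisfy Poincar\'e--Lefschetz duality, and obey the inequalities coming from the sequence of a pair and the Mayer--Vietoris sequence. They agree with the ordinary Betti numbers if the bundle is trivial, and they do not change if the structure group is extended to a group containing $G$. In particular, if $X$ is a closed 4--manifold over $G$ and $Y$ is a closed simply connected 4--manifold, then
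\begin{equation}\label{sum}
b_2^G(X \# Y) = b_2^G(X) + b_2(Y).
\end{equation}

\begin{defn}\label{sofic}
A group $G$ is called sofic if for every finite set $F \subset G$ and every $\epsilon > 0$ there are a finite non--empty set $\Omega$ and permutations $\omega \mapsto \omega g$ of $\Omega$, one for each $g \in G$, with the following properties. The element $1$ gives the identity, and for at least $(1-\epsilon)|\Omega|$ points $\omega$ we have $(\omega g)h=\omega(gh)$ for all $g,h \in F$ and $\omega g \neq \omega h$ for all distinct $g,h \in F$.
\end{defn}

Residually finite groups are sofic, and so are amenable groups, in particular solvable ones. The class of sofic groups is closed under subgroups, arbitrary direct products, and extensions with sofic kernel and amenable quotient~\cite{ES}. We can now state the main result of this section.

\begin{thm}\label{inequality}
Let $X$ be a closed smooth spin 4--manifold over a sofic group $G$. Then
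\[
b_2^G(X) \geq \frac{5}{4} |\sigma(X)|.
\]
\end{thm}

All the caps needed in the proof will be assembled from pieces of a single 5--dimensional bordism. To obtain this bordism we enlarge the group, as is done for $\rho$--invariants in~\cite{CW}. The homological argument in the next proof is the standard one from the theory of acyclic groups, see~\cite{BDH}.

\begin{lemma}\label{bordism}
Let $X$ be as in Theorem~\ref{inequality}, and let $X_0$ denote the same spin manifold with the trivial bundle. Then there are a sofic group $G' \supset G$ and an integer $n>0$ such that the disjoint unions $nX$ and $nX_0$ are spin bordant over $G'$.
\end{lemma}

\begin{proof}
For a sofic group $H$ put $H^+ = H^{\Z} \rtimes \Z$, where $H^{\Z}$ is the group of all functions $\Z \rightarrow H$ and $\Z$ acts by translation. This group is again sofic. Define homomorphisms $i,a,b \colon H \rightarrow H^+$ by sending $h$ to the function which equals $h$ on $\{0\}$, on $\{1,2,\dots\}$ and on $\{0,1,\dots\}$ respectively, and equals $1$ elsewhere. Then $i$ is injective, the images of $i$ and $a$ commute, $b(h)=i(h)a(h)$, and $a$ is conjugate to $b$.

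Suppose that a homomorphism $f \colon G \rightarrow H$ is zero on rational homology in all degrees $0<j<q$, and let $x \in H_q(G;\Q)$. The map $bf$ is the composition of the diagonal of $G$, the map $f \times f$, and the homomorphism $(h,h') \mapsto i(h)a(h')$. The diagonal sends $x$ to $x \otimes 1 + 1 \otimes x$ plus terms which are annihilated by $f \times f$. Hence
\[
(bf)_* x = (if)_* x + (af)_* x.
\]
Since $a_*=b_*$, we see that $if$ is zero on rational homology in all degrees $0<j \leq q$. Starting with the identity of $G$ and applying this four times, we get an embedding of $G$ into a sofic group $G'$ which is zero on $H_4(G;\Q)$.

The groups $\Omega_j^{Spin}$ are finite for $j=1,2,3$. Therefore the fundamental class gives an isomorphism from the reduced bordism group $\widetilde\Omega_4^{Spin}(BG') \otimes \Q$ to $H_4(G';\Q)$. The element $[X]-[X_0]$ of the reduced group is mapped to zero, so it has finite order.
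\end{proof}

\begin{proof}[Proof of Theorem~\ref{inequality}]
Both sides of the inequality are multiplied by $n$ if we replace $X$ by $nX$, and neither changes if we enlarge $G$. By Lemma~\ref{bordism} we can thus assume that there is a compact spin 5--manifold $U$ over $G$ with $\partial U = X \sqcup -X_0$. Triangulate $U$, order its vertices, and choose a lift of each vertex to $\widetilde U$. This identifies the vertices of $\widetilde U$ with the pairs $(v,g)$, $g \in G$. For every edge $u<v$ of $U$ there is an element $g_{uv} \in G$ such that the lifts of this edge join $(u,g)$ to $(v,gg_{uv})$. We choose the lifts so that $g_{uv}=1$ for all edges of $X_0$. After replacing $G$ by the subgroup generated by the $g_{uv}$, we can assume that $G$ is countable.

Choose a sequence of sets $\Omega$ as in Definition~\ref{sofic}, with $F$ exhausting $G$ and $\epsilon$ tending to zero. We write $d=|\Omega|$, and $o(d)$ stands for any quantity whose quotient by $d$ tends to zero along this sequence.

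Let us first build a finite model $L$ of $\widetilde U$. Its vertices are the pairs $(v,\omega)$ with $v$ a vertex of $U$ and $\omega \in \Omega$. For every edge $u<v$ of $U$ and every $\omega$ we join $(u,\omega)$ to $(v,\omega g_{uv})$. A set of vertices spans a simplex of $L$ if its elements are pairwise joined and their first coordinates span a simplex of $U$. Let $p \colon L \rightarrow U$ be the projection. An edge of $U$ at $v$ has exactly one lift at $(v,\omega)$, so $p$ is injective on the star of each vertex. In particular the number of simplices at a vertex of $L$ is bounded independently of $\Omega$.

By the ball of radius $\rho$ about a vertex we mean the full subcomplex on the vertices which can be reached from it along at most $\rho$ edges. For fixed $\rho$ the following holds.
\begin{itemize}
\item[$(*)$] For all but $o(d)$ vertices $(v,\omega)$ of $L$, the map $(u,g) \mapsto (u,\omega g)$ is an isomorphism from the ball of radius $\rho$ about $(v,1)$ in $\widetilde U$ to the ball of radius $\rho$ about $(v,\omega)$.
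\end{itemize}
To see this, suppose that $F$ contains all edge labels and all group elements occurring in the ball of radius $\rho+1$ about $(v,1)$, and that $\omega$ satisfies the conditions of Definition~\ref{sofic}. Then the map is injective on this larger ball and takes edges to edges. By the uniqueness of lifts of edges, it identifies the 1--skeleta of the balls of radius $\rho$. The higher simplices are determined by the edges according to the same rule in both complexes, and $(*)$ follows.

Next we cut a manifold out of $L$. Call a vertex of $L$ good if $p$ maps its star isomorphically onto the star of its image, and bad otherwise. By $(*)$ there are $o(d)$ bad vertices. Let $L'$ be the barycentric subdivision of $L$, and let $V \subset L'$ be the union of the closed stars in $L'$ of all good vertices. Every point of $V$ lies in the open star in $L$ of a good vertex. The map $p$ identifies this open star with an open subset of $U$, and within this subset $V$ corresponds to a union of barycentric stars of vertices of $U$. Any such union is a regular neighborhood of the full subcomplex of $U$ spanned by these vertices, and hence a PL 5--manifold~\cite[Chapter 3]{RS}. Thus $V$ is a compact PL 5--manifold and $p \colon V \rightarrow U$ is an immersion. It follows that $V$ is oriented and spin, so $\partial V$ is a closed smooth spin 4--manifold.

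Near an interior point of a simplex of $L$ all of whose vertices are good, $V$ coincides with $L$ and $p$ is a local homeomorphism. Such a point lies in $\partial V$ if and only if it lies over $\partial U$. Therefore the subcomplexes $\partial V$ and $p^{-1}(\partial U)$ of $L'$ differ in only $o(d)$ simplices. Now $p^{-1}(X_0)$ consists of $d$ disjoint copies of $X_0$. All but $o(d)$ of them contain no bad vertex, and these copies are unions of components of $\partial V$. Let $Z$ be what remains of $\partial V$ after they have been removed. So $Z$ consists of almost all of the complex $Y=p^{-1}(X)$, together with a cap made of $o(d)$ simplices. As $\sigma(\partial V)=0$, and as adding or deleting a simplex changes a Betti number by at most one, we have
\[
\sigma(Z) = d \, \sigma(X) + o(d), \qquad b_2(Z) = b_2(Y) + o(d).
\]
Applying~\eqref{furuta} to $Z$ gives
\begin{equation}\label{lower}
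b_2(Y) \geq \frac{5}{4} \, d \, |\sigma(X)| - o(d).
\end{equation}

It remains to bound $b_2(Y)$ from above, for which we use the easy half of the usual approximation argument~\cite[Chapter 13]{L}. Let $\Delta$ and $\widetilde\Delta$ be the Laplacians on the 2--chains of $Y$ and $\widetilde X$. These operators are non--negative, and their norms are bounded by a constant $c>0$ independent of $\Omega$. For fixed $j$, a diagonal entry of $(1-\Delta/c)^j$ depends only on a ball of bounded radius. So $(*)$ implies that
\[
b_2(Y) \leq \tr (1-\Delta/c)^j = d \sum_{\tau} \langle (1-\widetilde\Delta/c)^j \tilde\tau,\tilde\tau \rangle + o(d),
\]
where $\tau$ runs over the 2--simplices of $X$. Comparing with~\eqref{lower}, we find that the sum on the right is at least $\frac{5}{4}|\sigma(X)|$ for every $j$. As $j \rightarrow \infty$, the operators $(1-\widetilde\Delta/c)^j$ converge strongly to the projection onto the kernel of $\widetilde\Delta$, so the sum converges to $b_2^G(X)$.
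\end{proof}

\begin{example}
Suppose that $X$ is a closed connected smooth spin 4--manifold whose fundamental group $G$ is infinite and amenable, and take $\widetilde X$ to be the universal covering. Then $b_0^G(X)=b_1^G(X)=0$ by a theorem of Cheeger and Gromov (see~\cite{L}), and duality shows that $b_2^G(X)$ is the Euler characteristic. Hence $\chi(X) \geq \frac{5}{4}|\sigma(X)|$, whether or not $G$ is residually finite.
\end{example}

\section{Some computations for thickened 2--complexes}

Markov~\cite{Ma} used the boundaries of thickened presentation complexes to carry unsolvable problems from group theory into dimension four. In this section we choose presentations for which these boundaries contain many copies of $S^2 \times S^2$ if a given word is trivial, and have small second $L^2$--Betti number if it is not. The link between $L^2$--Betti numbers and the word problem which we use, the kernel of $1-w$, is well known; see~\cite{Gr} for related decision problems.

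Throughout this section we fix a finitely presented group
\[
G = \langle x_1,\dots,x_s \mid R_1,\dots,R_r \rangle
\]
and put $k=2r+1$ and $\ell=3k$. Let $E$ denote Freedman's closed simply connected topological 4--manifold whose intersection form is the negative definite form $E_8$. It is spin, and $\#^2 E \,\#\, \#^3 (S^2 \times S^2)$ is homeomorphic to the K3--surface~\cite{F}.

\begin{defn}\label{manifolds}
For a word $w$ in the $x_i^{\pm 1}$, let $K_w$ be the 2--complex of the presentation
\[
\Gamma_w = \langle x_1,\dots,x_s,t_1,\dots,t_{\ell} \mid R_1,\dots,R_r, \ t_1wt_1^{-1}w^{-1},\dots,t_{\ell}wt_{\ell}^{-1}w^{-1} \rangle .
\]
Choose a PL embedding of $K_w$ into $\R^5$, let $T_w$ be a regular neighborhood, and put
\[
N_w = \partial T_w, \qquad M_w = N_w \,\#\, \#^{2k} E .
\]
\end{defn}

The manifold $N_w$ is smooth and spin, and its signature is zero. The neighborhood $T_w$ has one handle for each cell of $K_w$, so it is obtained from a collar of $N_w$ by adding handles of index at least three. Hence $K_w$, $T_w$, $N_w$ and $M_w$ all have fundamental group $\Gamma_w$. We regard them as spaces over $G$ by means of the retraction $\Gamma_w \rightarrow G$ which sends each $t_i$ to $1$. Their finite coverings are given the pulled back $G$--bundles. Finally, let $K \subset K_w$ be the subcomplex obtained by omitting the last $\ell$ two--cells. Its fundamental group is the free product of $G$ with the free group on the $t_i$.

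\begin{lemma}\label{trivial}
If $w=1$ in $G$, then $N_w$ is diffeomorphic to $N \,\#\, \#^{\ell}(S^2 \times S^2)$ for some closed smooth 4--manifold $N$.
\end{lemma}

\begin{proof}
Let $N$ be the boundary of a regular neighborhood of $K$. Then $N_w$ is the result of surgery on $\ell$ disjoint circles in $N$ which represent the commutators $t_iwt_i^{-1}w^{-1}$ in $\pi_1(N)=\pi_1(K)$. These elements are trivial. Homotopic collections of circles in a 4--manifold are isotopic, so the circles can be moved to standard circles in disjoint balls. Each surgery therefore adds a connected summand which is an $S^2$--bundle over $S^2$. Since $N_w$ is spin, all these bundles are trivial.
\end{proof}

\begin{lemma}\label{nontrivial}
Suppose that $w \neq 1$ in $G$, and let $\widehat K \rightarrow K_w$ be a covering of finite degree $d$. Then
\[
b_2^G(\widehat K) \leq d \Big( r + \frac{\ell}{2} \Big).
\]
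\end{lemma}

\begin{proof}
Let $\Phi$ be the fiber of the covering, regarded as a right $\Gamma_w$--set, and let $\mathcal H$ be the space of square summable functions on $\Phi \times G$. The group $\Gamma_w$ acts on it diagonally from the right. The commuting left action of $G$ makes it a Hilbert module of von Neumann dimension $d$. The number $b_2^G(\widehat K)$ is the dimension of the kernel of the boundary map
\[
\partial_2 \colon \mathcal H^{r+\ell} \rightarrow \mathcal H^{s+\ell},
\]
which is given by the Fox derivatives of the relators.

The generator $t_i$ occurs only in the relator $t_iwt_i^{-1}w^{-1}$. The corresponding derivative is $1-t_iwt_i^{-1}$, which equals $1-w$ in $\Z\Gamma_w$. Consequently
\[
\ker \partial_2 \subset \mathcal H^r \oplus (Q \mathcal H)^{\ell},
\]
where $Q$ is the orthogonal projection onto the vectors fixed by $w$. Let $A$ be the unitary operator by which $w$ acts. As $w \neq 1$ in $G$, it fixes no point of $\Phi \times G$, so the von Neumann traces of $A$ and $A^*$ vanish. The spectral theorem gives $4Q \leq 2+A+A^*$. Taking traces, we see that $Q \mathcal H$ has dimension at most $\frac{d}{2}$.
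\end{proof}

\begin{prop}\label{estimate}
Suppose that $w \neq 1$ in $G$, and let $\widehat M \rightarrow M_w$ be a connected covering of finite degree $d$. Then
\[
b_2^G(\widehat M) \leq (20k-1)d < \frac{5}{4} |\sigma(\widehat M)|.
\]
\end{prop}

\begin{proof}
Let $\widehat K$, $\widehat T$ and $\widehat N=\partial \widehat T$ be the corresponding coverings of $K_w$, $T_w$ and $N_w$. By the sequence of the pair, duality and Lemma~\ref{nontrivial},
\[
b_2^G(\widehat N) \leq b_2^G(\widehat T) + b_3^G(\widehat T,\widehat N) = 2 b_2^G(\widehat K) \leq (2r+3k)d = (4k-1)d.
\]
Since $E$ is simply connected, $\widehat M = \widehat N \,\#\, \#^{2kd} E$. The first inequality now follows from~\eqref{sum}, and the second from $\sigma(\widehat M)=-16kd$.
\end{proof}

\section{A smoothability criterion}

In this section we combine Theorem~\ref{inequality} with the computations above to determine which of the manifolds $M_w$ are smoothable. We then apply the result to a group with unsolvable word problem.

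\begin{thm}\label{criterion}
Let $G$ be a finitely presented sofic group. The manifolds $M_w$ are closed spin 4--manifolds with vanishing Kirby--Siebenmann invariant, and their homology groups and intersection forms do not depend on $w$. The following statements are equivalent.
\begin{enumerate}
\item\label{word} The word $w$ represents the identity of $G$.
\item\label{smooth} $M_w$ admits a smooth structure.
\item\label{triang} $M_w$ is homeomorphic to a simplicial complex.
\item\label{virtual} Some finite covering of $M_w$ is homotopy equivalent to a closed smooth 4--manifold.
\end{enumerate}
\end{thm}

\begin{proof}
The Kirby--Siebenmann invariant takes values in $\Z_2$ and is additive under connected sums. It vanishes for $M_w$ because the number of summands $E$ is even. The group $H_1(M_w;\Z)=H_1(G;\Z) \oplus \Z^{\ell}$ and the Euler characteristic are independent of $w$, and they determine all homology groups. The last $\ell$ two--cells of $K_w$ are cycles, so $b_2(N_w)=2b_2(K_w)>0$. Hence the intersection form of $M_w$ is even and indefinite, and it is determined by its rank and its signature $-16k$.

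If~\eqref{word} holds, then Lemma~\ref{trivial} and the equation $\ell=3k$ show that $M_w$ is homeomorphic to $N \,\#\, \#^k K3$, which proves~\eqref{smooth}. Statements~\eqref{smooth} and~\eqref{triang} are equivalent for every closed 4--manifold. Indeed, smooth manifolds can be triangulated, and by the 3--dimensional Poincar\'e conjecture every triangulation of a 4--manifold is a PL structure. Clearly~\eqref{smooth} implies~\eqref{virtual}.

Finally, suppose that a finite covering $\widehat M$, which we can take to be connected, is homotopy equivalent to a closed smooth 4--manifold $X$. Stiefel--Whitney classes are homotopy invariants, so $X$ is spin. Pull the $G$--bundle back to $X$. Then Theorem~\ref{inequality} gives
\[
b_2^G(\widehat M) = b_2^G(X) \geq \frac{5}{4}|\sigma(X)| = \frac{5}{4}|\sigma(\widehat M)|.
\]
By Proposition~\ref{estimate} this forces $w=1$ in $G$.
\end{proof}

The next example shows that the last step cannot be replaced by an application of Furuta's theorem to finite coverings, and that even the $11/8$ conjecture would not suffice.

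\begin{example}
Let $G$ be Houghton's group of those permutations of $\mathbb N \times \{1,2,3\}$ which act on each of the three rays by a translation outside a finite set. It is finitely presented~\cite{Br}. The finitely supported permutations form a locally finite normal subgroup with quotient $\Z^2$, so $G$ is amenable. Let $w$ be a word representing a 3--cycle. By Theorem~\ref{criterion}, no finite covering of $M_w$ is smoothable.

On the other hand, $w$ lies in the infinite simple group of even finitely supported permutations. So $w$ and its conjugates lie in every subgroup of finite index of $\pi_1(K)$, and the same is true for the commutators $t_iwt_i^{-1}w^{-1}$. Consider a connected covering $\widehat K \rightarrow K_w$ of degree $d$. The first homology of the preimage of $K$ is finitely generated, hence residually finite, so all lifts of these commutators are null--homologous in it. This gives $b_2(\widehat K) \geq \ell d$. The corresponding covering of $N_w$ has $\chi(\widehat N)=2\chi(\widehat K)$ and $b_1(\widehat N)=b_1(\widehat K)$, so $b_2(\widehat N)=2b_2(\widehat K) \geq 6kd$. Therefore
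\[
b_2(\widehat M) \geq 22kd = \frac{11}{8} |\sigma(\widehat M)|.
\]
Thus every connected finite covering of $M_w$ has vanishing Kirby--Siebenmann invariant and the intersection form of a connected sum of K3--surfaces and copies of $S^2 \times S^2$.
\end{example}

To speak about algorithms we need finite descriptions of 4--manifolds which may have no triangulation. Every integral homology 3--sphere bounds a compact contractible topological 4--manifold, which is unique up to homeomorphism relative to the boundary~\cite{F},~\cite{FQ}. This suggests the following convention, which is used for simply connected manifolds, in the language of Kirby diagrams, in~\cite{Ba}.

\begin{defn}
A description is a finite simplicial complex $W$ which is a connected oriented PL 4--manifold whose boundary is an integral homology sphere. The manifold described by $W$ is the union of $W$ and the contractible manifold with the same boundary.
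\end{defn}

\begin{thm}\label{undecidable}
There is no algorithm which decides, given a description, whether the closed topological 4--manifold it describes is smoothable. In fact, the descriptions of non--smoothable manifolds are not recursively enumerable. Both statements remain true if one only considers spin manifolds with vanishing Kirby--Siebenmann invariant which have certain fixed homology groups and a certain fixed intersection form. They also remain true if smoothability is replaced by property~\eqref{triang} or~\eqref{virtual} of Theorem~\ref{criterion}.
\end{thm}

\begin{proof}
O. Kharlampovich~\cite{Kh} constructed a finitely presented solvable group $G$ with unsolvable word problem. Being solvable, $G$ is sofic. Fix a finite presentation. The words representing the identity form a set which is recursively enumerable but not recursive, so its complement is not recursively enumerable. By Theorem~\ref{criterion}, it only remains to check that a description of $M_w$ can be computed from $w$.

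Triangulate $K_w$ and place its vertices at distinct integral points of the curve $(t,t^2,\dots,t^5)$. Any six such points are affinely independent, so this gives an embedding into $\R^5$ which is linear on simplices. Triangulate a large cube so that a subdivision of $K_w$ is a subcomplex of its interior, and let $T_w$ be the second derived neighborhood of this subcomplex. These steps only involve linear algebra over $\Q$, and they produce a triangulation of $N_w$.

Let $B$ be the boundary connected sum of $2k$ copies of the negative definite $E_8$--plumbing, with a triangulation chosen once and for all. By Freedman's classification, $B$ describes $\#^{2k}E$. Hence the interior connected sum $N_w \# B$, which can be formed simplicially, describes $M_w$.
\end{proof}

\begin{remark}
The fundamental groups of the manifolds in this proof vary with $w$ and contain $G$. We make no claim about manifolds with a fixed fundamental group. In the simply connected case the $11/8$ conjecture would imply that smoothability is decidable. Our argument also leaves open whether Theorem~\ref{inequality} holds without the assumption that $G$ is sofic.
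\end{remark}

The same manifolds lead to an undecidable problem whose input is an ordinary closed triangulated manifold.

\begin{cor}
There is an integer $\ell$ for which no algorithm can do the following. Given a closed PL 4--manifold which is known to have $\#^{\ell}(S^2 \times S^2)$ as a topological connected summand, decide whether it has $\#^{\ell}(S^2 \times S^2)$ as a smooth connected summand.
\end{cor}

\begin{proof}
Take $G$ as in the last proof and put $X_w = N_w \,\#\, \#^k K3$. This manifold is homeomorphic to $M_w \,\#\, \#^{\ell}(S^2 \times S^2)$. If $w=1$, it has the required smooth summand by Lemma~\ref{trivial}. Conversely, suppose that $X_w = Z \,\#\, \#^{\ell}(S^2 \times S^2)$ with $Z$ smooth. Then $Z$ is a spin manifold over $G$ with $\sigma(Z)=\sigma(M_w)$, and $b_2^G(Z)=b_2^G(M_w)$ by~\eqref{sum}. Theorem~\ref{inequality} and Proposition~\ref{estimate} show that $w=1$.
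\end{proof}

By Theorem~\ref{undecidable}, every effectively given list of computable smoothing obstructions, gauge theoretical or not, misses some non--smoothable manifold. The same applies to formal proofs. If $w=1$ in Kharlampovich's group, this has a finite verification, so the axioms ZFC of set theory prove that $M_w$ is smoothable. Assuming that ZFC is consistent, the words $w$ for which it proves that $M_w$ is not smoothable are therefore all non--trivial. They form a recursively enumerable set, which cannot contain every non--trivial word. This yields our last result.

\begin{cor}
If ZFC is consistent, there is a description of a closed topological 4--manifold which is not smoothable, but for which this cannot be proved in ZFC.
\end{cor}

\end{document}
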